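# The Muskat problem is the sharp-interface limit of the incompressible porous media equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local well-posedness for stably stratified Darcy flow, with a lifespan and bounds that do not depend on the regularity of the stratification. The density and viscosity profiles may be smooth, or may have arbitrarily many jumps at arbitrarily small distances. The data may be large, have only Sobolev regularity, and the dimension is arbitrary. We then replace a stable Muskat interface by a monotone transition layer of thickness $\delta$. For small $\delta$, the solution exists on any compact time interval on which the Muskat solution is regular and stable. The layer stays within $O(\delta)$ of the Muskat interface.

## 1. Introduction

Let $n=d+1\ge2$ and $(x,y)\in\mathbb R^d\times\mathbb R$. The incompressible porous media system for the density $\rho$, viscosity $\nu$ and velocity $u(t)\in L^2(\mathbb R^n)$ is

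$$\rho_t+u\cdot\nabla\rho=0,\quad \nu_t+u\cdot\nabla\nu=0,\quad \nu u=-\nabla p-\rho e_n,\quad \operatorname{div}u=0. \tag{IPM}$$

The Muskat problem is the case in which $(\rho,\nu)$ takes two values, separated by a graph $y=f(t,x)$. We ask whether solutions with a thin transition layer exist for a time independent of its thickness, and whether they converge to the Muskat solution.

### Previous results

* Smooth solutions with constant viscosity exist locally in time [CGO]. For a layer of thickness $\delta$, the lifespan given by that theory tends to zero with $\delta$. Blow-up from smooth data has recently been announced [Da, Zh].
* The stability theorems [El, BCSW, BMN] concern small perturbations of smooth, uniformly decreasing profiles. They do not cover a thin curved layer.
* The stable Muskat problem is locally well posed [CG1]. Nguyen and Pausader [NP] treat all dimensions, viscosity jumps and all subcritical Sobolev spaces.
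* For several interfaces, local theory is in [CG2, BM] and small-data decay in [Wa]. The constants depend on the distances between the interfaces.
* The best result uniform in the thickness is due to Castro and Zou [CZ]. They consider three fluids of equal viscosity in the plane, with two interfaces at distance comparable to $\delta$. They obtain a lifespan independent of $\delta$ for **small, real-analytic** data. They explain that antisymmetric interactions between the interfaces lose a derivative, and that this prevents their proof from working in Sobolev spaces. The analogous result for SQG [FR] also needs analyticity.

### What is new

We remove both analyticity and smallness. We allow any number of layers, continuous stratification, variable viscosity and any dimension (Theorem 1). We prove Lipschitz dependence on the profile in $L^2$ (Theorem 2). We prove the sharp-interface limit, with an interface error of the order of the layer thickness (Theorem 3). To my knowledge, this is the first derivation of the stable Muskat problem from continuous solutions of (IPM).

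### Method

The starting point is the idea of Chen and Walsh [CW] for steady water waves. In coordinates adapted to the level sets of the density, layered and continuous stratifications solve a single divergence-form equation. The profile enters it only as a bounded coefficient. One differentiates only along the level sets, recovers normal derivatives from the conormal flux, and uses only the sign of the derivative of the profile. Related ideas appear for laminates [CKV] and vortex patches [Ch]. Level-set coordinates for (IPM) also appear in [CZ, BCSW].

For the evolution problem, the additional ingredient is Lemma 6. The linearized equation is controlled by the *Dirichlet energy of the displacement of all the level sets*, including those in the homogeneous fluid. In this energy, the terms that lose a derivative have a div–curl structure, and what remains of them has a sign.

## 2. Formulation and results

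### Level-set coordinates

Write the material surfaces as $y=z+w(t,x,z)$, and put $\Phi(x,z)=(x,z+w)$. We look for solutions with

$$\rho\circ\Phi=\varrho(z),\qquad \nu\circ\Phi=\mu(z),\qquad p\circ\Phi=P-\int_0^z\varrho .$$

We call $(\varrho,\mu)$ the *profile*. In these coordinates $\nabla=(\nabla_x,\partial_z)$, and vectors are split as $G=(G_h,G_n)$. Set

$$a=\nabla_xw,\quad J=1+w_z,\quad A=\begin{pmatrix}JI&-a\\-a^T&(1+|a|^2)/J\end{pmatrix},\quad U=(\nabla w,\nabla P).$$

The system becomes

$$F=\mathcal F(U):=-\mu^{-1}A(\nabla P+\varrho\nabla w),\qquad \operatorname{div}F=0, \tag{1}$$

$$w_t=v:=F_n. \tag{2}$$

Given $w$ and the profile, (1) determines $\nabla P\in L^2$ by the Lax–Milgram theorem. Put $q=(P_z-\varrho)/J$ and $b=F_h/J$. The first equation in (1) is then equivalent to

$$q=\frac{a\cdot\nabla_xP-\varrho-\mu v}{1+|a|^2},\qquad b=\frac{qa-\nabla_xP}{\mu}. \tag{3}$$

Thus $q$ and $b$ are smooth functions of the profile and of

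$$Z=(a,\nabla_xP,v).$$

The vector $Z$ will be continuous across every interface, because

$$Z_z=(\nabla_xw_z,\ \nabla_xP_z,\ -\operatorname{div}_xF_h). \tag{4}$$

### Spaces

Fix an integer $m>d/2+3$. Write

$$\|g\|_k=\|g\|_{L^2_zH^k_x},\qquad |g|_k=\|g\|_{L^\infty_zH^k_x},\qquad E_k(w)=\|w\|_k+\|\nabla w\|_k .$$

Let $X^m$ have the norm $E_m(w)+|w_z|_{m-2}$. For $R\ge1$ put

$$\mathcal B_R=\{w:\|w\|_{X^m}\le R,\ J\ge1/R\},$$

$$\mathcal P_R=\{(\varrho,\mu)\in BV_{\rm loc}(\mathbb R)^2:\ |\varrho|\le R,\ 1/R\le\mu\le R\}.$$

No bound on the variation of the profile is imposed. A *solution on $[0,T]$* is a function $w\in C([0,T];H^1(\mathbb R^n))$ that stays in some $\mathcal B_{R'}$ and satisfies (1)–(2).

Every solution gives a weak solution of (IPM), with $u\circ\Phi=(b,v+a\cdot b)$. Indeed, $\Phi$ is bi-Lipschitz, (3) is Darcy's law, and $\operatorname{div}F=0$ is the Piola transform of $\operatorname{div}u=0$. By (2), the Lipschitz label $z(t,x,y)$ is transported by $u$, and hence so is every bounded function of it.

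If the profile is Lipschitz, then so are $\rho,\nu,u$, by (3), (4) and Lemma 4 below. In that case we obtain the only Lipschitz solution of (IPM) with these data. To see this, compare two such solutions. Darcy's law gives $\|u-\tilde u\|_{L^2}\lesssim\|(\rho-\tilde\rho,\nu-\tilde\nu)\|_{L^2}$, and Gronwall's inequality applies to the transport equations.

### The stability condition

We say that $(\varrho,\mu,v)$ satisfies $(\mathrm{RT}_\kappa)$ if, for every $x$,

$$\varrho'+v(x,\cdot)\,\mu'+\kappa|\mu'|\le R\,dz\quad\text{as measures in }z. \tag{$\mathrm{RT}_\kappa$}$$

At a jump this is the Rayleigh–Taylor condition. **For constant viscosity it holds whenever $\varrho$ is nonincreasing.**

All constants below may depend on $d$ and $m$.

**Theorem 1 (uniform well-posedness).** *For every $R\ge1$ there are $T,C>0$ with the following property. Let $(\varrho,\mu)\in\mathcal P_R$ and $w_0\in\mathcal B_R$, and assume $(\mathrm{RT}_{1/R})$ initially. Then there is a unique solution on $[0,T]$ with $w(0)=w_0$. It stays in $\mathcal B_C$ and satisfies $(\mathrm{RT}_{1/(2R)})$.*

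**Theorem 2 (dependence on the profile).** *For all $R\ge1$ and $T>0$ there are $\theta,C>0$ with the following property. Let $\bar w$ be a solution on $[0,T]$ with profile $(\bar\varrho,\bar\mu)\in\mathcal P_R$, which stays in $\mathcal B_R$ and satisfies $(\mathrm{RT}_0)$. Let $w_0\in\mathcal B_R$ and $(\varrho,\mu)\in\mathcal P_R$. Suppose that $(\varrho,\mu,\bar v(t))$ satisfies $(\mathrm{RT}_{1/R})$ for all $t$. Put*

$$D_k=E_k(w_0-\bar w(0))+\|(\varrho-\bar\varrho,\mu-\bar\mu)\|_{L^2(\mathbb R)}.$$

*If $D_0\le\theta$, then the solution with data $(w_0,\varrho,\mu)$ exists on $[0,T]$, stays in $\mathcal B_C$, and satisfies*

$$E_k(w-\bar w)+\|(U-\bar U,F-\bar F)\|_k\le CD_k,\qquad 0\le k\le m-3 .$$

For the sharp-interface limit, fix densities $\rho_->\rho_+>0$ and a viscosity law $M\in C^1([0,1];(0,\infty))$. A mixture with concentration $c$ of the upper fluid has density $\rho_--(\rho_--\rho_+)c$ and viscosity $M(c)$.

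**Theorem 3 (sharp-interface limit).** *Let $m\ge d/2+5$ and $T<\infty$. Let $f\in C([0,T];H^{m+1}(\mathbb R^d))$ solve the Muskat problem for the two pure fluids, with velocity $u$. Assume*

$$\inf_{c,t,x}\ \big(\rho_--\rho_+-M'(c)f_t(t,x)\big)>0. \tag{5}$$

*For every $R\ge1$ there are $\delta_0,C>0$ such that the following holds for $0<\delta\le\delta_0$.*

*Let $c_\delta$ be any nondecreasing function equal to $0$ for $z<-\delta$ and to $1$ for $z>\delta$. Let $w_0\in\mathcal B_R$ satisfy $\|w_0(\cdot,0)-f(0)\|_{H^{m-9/2}}\le R\delta$. Prescribe the initial concentration $c_\delta(z)$ on the surface $y=z+w_0(x,z)$.*

*Then (IPM) has a solution on all of $[0,T]$, with velocity $u^\delta$. The fluids are pure outside a layer foliated by material graphs $y=z+w(t,x,z)$, $|z|\le\delta$. For these $z$ and all $t\in[0,T]$,*

$$C^{-1}\le1+w_z\le C,\qquad \|w(t,\cdot,z)\|_{H^{m+1/2}}\le C,$$

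$$\|w(t,\cdot,z)-f(t)\|_{H^{m-9/2}}\le C\delta,\qquad \|u^\delta(t)-u(t)\|_{L^2(\mathbb R^n)}\le C\delta^{1/2}.$$

*If $c_\delta$ is Lipschitz, this is the unique Lipschitz solution, and $\|\nabla\rho(t)\|_{L^\infty}\le C\|c_\delta'\|_{L^\infty}$.*

The basic example is the initial concentration $c_\delta(y-f(0,x))$. Since $H^{m-9/2}\subset L^\infty$, the layer stays within distance $C\delta$ of the Muskat interface. If the hypotheses on $f$ hold for every $T$, the lifespan tends to infinity as $\delta\to0$.

Condition (5) is automatic for constant viscosity. For affine $M$ it is exactly the Rayleigh–Taylor condition of the Muskat problem. For general $M$ it is a curved-front version of Dumoré's criterion for miscible displacement [Du].

### Two consequences for constant viscosity

**(a) Many thin layers.** Consider interfaces $y=z_j+f_j(x)$, with $z_1<\dots<z_N\le z_1+R$. Let the densities decrease upwards and be bounded by $R$. Put $g_j=(f_{j+1}-f_j)/(z_{j+1}-z_j)$, and assume

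$$\|f_j\|_{H^{m+1}}\le R,\qquad \|g_j\|_{H^m}\le R,\qquad 1+g_j\ge1/R .$$

Then the multiphase Muskat problem has a lifespan depending only on $R$. To see this, interpolate the $f_j$ linearly in $z$, cut off slowly outside $[z_1,z_N]$, and apply Theorem 1. The case $d=1$, $N=2$, $m=4$ gives the uniform lifespan of [CZ] for large $H^5$ data. For smoother data, Theorem 3 also gives convergence to the two-phase solution.

**(b) The many-layer limit.** A nonincreasing $\varrho$ with compactly supported derivative is within $O(1/N)$ in $L^2$ of a nonincreasing step function with $N$ jumps. By Theorem 2, the corresponding multiphase Muskat solutions converge to the solution with profile $\varrho$ at rate $1/N$.

Apart from standard Sobolev calculus, the proofs use one external result, and only for Theorem 3. By [NP, Theorem 2.4 and Remark 2.5], two-phase Muskat solutions satisfying the Rayleigh–Taylor condition are unique in $L^\infty_tH^s_x$ for $s>1+d/2$.

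## 3. Elliptic estimates

The symbol $\partial^\alpha$ always denotes derivatives in $x$. These commute with $\varrho$ and $\mu$. We use the trace inequalities

$$|g|_{k-1/2}\lesssim\|g\|_k+\|g_z\|_{k-1},\qquad |g|_k^2\lesssim\|g\|_k\|g_z\|_k. \tag{6}$$

In particular, $|w|_{k+1/2}\lesssim E_k(w)$. Note also that $H^{m-2}(\mathbb R^d)\subset W^{1,\infty}$.

Let $Y$ have the norm $\|g\|_m+|g|_{m-2}$. By Moser's inequalities for each fixed $z$, $Y$ is an algebra. Smooth maps vanishing at the origin act on it in a locally Lipschitz way, uniformly in the parameters $\varrho(z),\mu(z)$. If $w\in X^m$, then $\nabla w\in Y$.

**Lemma 4.** *For a profile in $\mathcal P_R$, the map $w\mapsto(U,F)$ defined by (1) is bounded and Lipschitz from $\mathcal B_R\subset X^m$ to $Y$. The constants depend only on $R$.*

*Proof.* Let $\mathbb A=\lambda_0(z)I+\mathbb A_1$ be symmetric and uniformly elliptic, with $\lambda_0$ bounded and $\mathbb A_1\in Y$. Suppose that $\nabla\pi,g\in Y$ and that $G=\mathbb A\nabla\pi+g$ is divergence free. We claim that

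$$\|\nabla\pi\|_Y\lesssim\|g\|_Y. \tag{7}$$

Testing with $\pi$ gives $\|(\nabla\pi,G)\|_0\lesssim\|g\|_0$. Next apply $\partial^\alpha$, $|\alpha|\le m$, and test with $\partial^\alpha\pi$. Moser's commutator estimate gives

$$\|(\nabla\pi,G)\|_m\lesssim\|g\|_m+\|\nabla\pi\|_{m-1}+|\nabla\pi|_{m-2}.$$

Since $\partial_zG_n=-\operatorname{div}_xG_h$, (6) gives $|(\nabla_x\pi,G_n)|_{m-2}\lesssim\|(\nabla\pi,G)\|_{m-1}$. Solving the last component of $G=\mathbb A\nabla\pi+g$ for $\pi_z$, we get

$$|\nabla\pi|_{m-2}\lesssim\|(\nabla\pi,G)\|_{m-1}+|g|_{m-2}.$$

Interpolating $\|\cdot\|_{m-1}$ between $\|\cdot\|_0$ and $\|\cdot\|_m$ proves (7).

Let $Q$ be the $L^2$ projection onto gradients. It is bounded on $L^2_zH^m_x$. The trace argument just given, applied to the divergence-free field $Qg-g$, shows that it is bounded on $Y$.

By (7), the operators $Q\big((1-\sigma)I+\sigma\mu^{-1}A\big)$, $0\le\sigma\le1$, are uniformly bounded below on $QY$. At $\sigma=0$ the operator is the identity. By the method of continuity, all of them are invertible. Hence the $L^2$ solution of (1) lies in $Y$ and is bounded there. Applying (7) to the difference of two solutions gives the Lipschitz bound. ∎

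By (4) and (6), $|Z|_{m-1}\lesssim1$ and $Z$ is Lipschitz in $(x,z)$. Consider two configurations in $\mathcal B_R\times\mathcal P_R$, possibly with different profiles. The same inequalities and interpolation give

$$|Z-\bar Z|_{k-1}\lesssim\|(U-\bar U,F-\bar F)\|_k\qquad(1\le k\le m), \tag{8}$$

$$|Z-\bar Z|_{m-1}\lesssim\|(U-\bar U,F-\bar F)\|_0^{1/(2m)}. \tag{9}$$

Call $\lambda=\lambda_0(z)+\lambda_1(x,z)$ a *coefficient* if $\|\lambda_0\|_\infty+|\lambda_1|_{m-2}\lesssim1$. Smooth functions of $(\varrho,\mu,U,1/J)$ are coefficients when $|U|_{m-2}\lesssim1$ and $J\gtrsim1$. Multiplication by a coefficient is bounded for $\|\cdot\|_k$, $0\le k\le m-2$. Moreover,

$$\|[\partial^\alpha,\lambda]V\|_i\lesssim\|V\|_{|\alpha|-1+i}\qquad(i=0,1;\ 1\le|\alpha|\le m-3), \tag{10}$$

$$\|V\otimes V\|_{k+1}\lesssim|V|_{m-2}\|V\|_k\qquad(0\le k\le m-3). \tag{11}$$

These follow from Leibniz's rule and the inclusion $H^{s_1}\cdot H^{s_2}\subset L^2(\mathbb R^d)$ for $s_1,s_2\ge0$, $s_1+s_2>d/2$. In every term the available indices sum to at least $m-3$. In (11), the factor with more derivatives is estimated by $|V|_{m-2}$.

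Fix $\bar w\in\mathcal B_R$ and a profile $(\bar\varrho,\bar\mu)\in\mathcal P_R$, with associated $\bar{\mathcal F},\bar U,\bar F$. An *approximate configuration with error $g$* is a triple $(w,\nabla P,F)$ with $w,U,F\in L^2_zH^{m-2}_x$ and

$$|U|_{m-2}\le R,\qquad J\ge1/R,\qquad \operatorname{div}F=0,\qquad F=\bar{\mathcal F}(U)+g .$$

A solution of (1) with $w\in\mathcal B_R$ and another profile in $\mathcal P_R$ is an example, after enlarging $R$. Its error is

$$g=(\bar\mu^{-1}-\mu^{-1})A\nabla P+(\bar\varrho/\bar\mu-\varrho/\mu)A\nabla w .$$

Because $U$ is bounded in $L^\infty_zH^{m-2}_x$,

$$\|g\|_{m-2}\lesssim\|(\varrho-\bar\varrho,\mu-\bar\mu)\|_{L^2(\mathbb R)}. \tag{12}$$

**Lemma 5.** *For an approximate configuration and $0\le k\le m-3$,*

$$\|(U-\bar U,F-\bar F)\|_k\lesssim\|\nabla(w-\bar w)\|_k+\|g\|_k .$$

*Proof.* Since $\bar{\mathcal F}$ is affine in $\nabla P$,

$$F-\bar F=-\bar\mu^{-1}\bar A\nabla(P-\bar P)+\lambda\nabla(w-\bar w)+g$$

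for a matrix coefficient $\lambda$. Apply $\partial^\alpha$, test with $\partial^\alpha(P-\bar P)$, use (10), and induct on $|\alpha|$. ∎

By Lemmas 4 and 5 and interpolation, every solution has $U,F\in C_tL^2_zH^{m-1}_x$.

## 4. The linearized energy inequality

To construct solutions we also consider

$$w_t=v+\varepsilon\Delta_xw,\qquad 0\le\varepsilon\le1, \tag{$2_\varepsilon$}$$

coupled to (1). For $\varepsilon>0$, a solution will mean one with $\inf J>0$ that belongs to $C^1_tX^k$ for every $k\ge m$.

Differentiating $F_h=Jb$ and (3) gives the linearization

$$D\mathcal F(U)[\nabla\eta,\nabla\pi]=-\mu^{-1}A(\nabla\pi-q\nabla\eta)+(\eta_zb,\,-b\cdot\nabla_x\eta). \tag{13}$$

The combination $\nabla\pi-q\nabla\eta$ corresponds to Alinhac's good unknown [Al].

**Lemma 6.** *Let $w$ solve (1), $(2_\varepsilon)$ on $[0,T]$, with profile in $\mathcal P_R$. Assume $(\mathrm{RT}_0)$ and $|(U,F)|_{m-2}+\|1/J\|_\infty\le\Lambda$. Suppose that*

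$$G=D\mathcal F(U)[\nabla\eta,\nabla\pi]+r,\qquad \operatorname{div}G=0,\qquad \eta_t=G_n+\varepsilon\Delta_x\eta+s .$$

*Here $\eta\in C^1_tH^1$, $s\in L^\infty_tH^1$, and $\nabla\eta,\nabla\pi,r\in L^\infty_tL^2_zH^1_x$. If $\varepsilon>0$, assume also $\nabla\eta\in L^\infty_tL^2_zH^2_x$. Then*

$$E_0(\eta(t))\le CE_0(\eta(0))+C\int_0^t\big(\|r\|_1+E_0(s)\big)\,dt',\qquad C=C(R,\Lambda,T).$$

*Proof.* The functions $A,q,b$ and their $x$-gradients are bounded, and $A$ is uniformly elliptic. By (4), $Z$ is Lipschitz in $(x,z)$. Testing $\operatorname{div}G=0$ with $\pi$ gives

$$\|\nabla\pi\|_0+\|G\|_0\lesssim\|\nabla\eta\|_0+\|r\|_0. \tag{14}$$

Define

$$\mathcal E=\frac12\int\mu A\nabla\eta\cdot\nabla\eta\,dx\,dz\ \simeq\ \|\nabla\eta\|_0^2 .$$

Write $\mathcal O$ for any term bounded by $C\|\nabla\eta\|_0\big(\|\nabla\eta\|_0+\|r\|_1+E_0(s)\big)$.

*Step 1: reduction to the top-order term.* Suppose first that $\varepsilon=0$. Then $\nabla w_t=\nabla v$ is bounded, so $A_t$ contributes $\mathcal O$ to $\mathcal E'$. Since $\operatorname{div}G=0$,

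$$\nabla G_n=(\nabla_xG_n,-\operatorname{div}_xG_h)=\sum_{j=1}^dS_j\partial_jG,\qquad S_j=e_je_n^T-e_ne_j^T .$$

Only $x$-derivatives occur on the right. So $r$ contributes $\mathcal O$, as does $s$.

The last term of (13) contributes $-(b\cdot\nabla_x)\nabla\eta+O(|\nabla\eta|)$ to $\nabla G_n$. After integration by parts in $x$, it too contributes $\mathcal O$ to $\mathcal E'$.

In the remaining term, $\mu$ cancels. Using (14), we obtain

$$\mathcal E'=\mathcal I+\mathcal O,\qquad \mathcal I=\sum_{j=1}^d\int K^j\cdot(q\nabla\partial_j\eta-\nabla\partial_j\pi),$$

where

$$K^j_l=\sum_{k=1}^nB^j_{kl}\,\partial_k\eta,\qquad B^j=AS_jA .$$

If $\varepsilon>0$, there are two more terms:

$$\varepsilon\int\mu A\nabla\eta\cdot\Delta_x\nabla\eta+\frac\varepsilon2\int\mu\,DA[\Delta_x\nabla w]\nabla\eta\cdot\nabla\eta .$$

Integrate each by parts once in $x$. Their sum is at most

$$-C^{-1}\varepsilon\|\nabla_x\nabla\eta\|_0^2+C\varepsilon\|\nabla\eta\|_0\big(\|\nabla\eta\|_0+\|\nabla_x\nabla\eta\|_0\big)\le C'\|\nabla\eta\|_0^2 .$$

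*Step 2: the div–curl structure.* We claim that

$$\mathcal I\le C\|\nabla\eta\|_0\big(\|\nabla\eta\|_0+\|\nabla\pi\|_0\big). \tag{15}$$

We prove this at a fixed time, without using any equation relating $\eta$ and $\pi$. Both sides are continuous in $\eta$ for the norm $E_1$, so we may assume $\eta\in C_c^\infty$.

The matrix $B^j$ is antisymmetric, with entries $B^j_{kl}=A_{kj}A_{nl}-A_{kn}A_{jl}$. Its last column is

$$B^j_{nn}=0,\qquad B^j_{kn}=\Gamma_{jk}:=(1+|a|^2)\delta_{jk}-a_ja_k\quad(k\le d).$$

The possibly discontinuous quantity $J$ has cancelled, so this column is Lipschitz in $z$. In $\sum_l\partial_lB^j_{kl}$, the other columns are differentiated only in $x$. This sum is therefore bounded. By antisymmetry,

$$\operatorname{div}K^j=\sum_{k,l}(\partial_lB^j_{kl})\,\partial_k\eta=O(|\nabla\eta|). \tag{16}$$

Consequently

$$\Big|\int K^j\cdot\nabla\partial_j\pi\Big|=\Big|\int\partial_j\pi\,\operatorname{div}K^j\Big|\lesssim\|\nabla\eta\|_0\|\nabla\pi\|_0 .$$

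*Step 3: the sign.* Write

$$K^j\cdot\nabla\partial_j\eta=\operatorname{div}(K^j\partial_j\eta)-\partial_j\eta\,\operatorname{div}K^j .$$

Multiply by $q$ and integrate. Use (16), and integrate the horizontal part of the divergence by parts. This gives

$$\sum_j\int qK^j\cdot\nabla\partial_j\eta=\int q\,\partial_z\big(\Gamma\nabla_x\eta\cdot\nabla_x\eta\big)+O(\|\nabla\eta\|_0^2).$$

Since $\Gamma\ge I$, the function $\Gamma\nabla_x\eta\cdot\nabla_x\eta$ is nonnegative. It is also Lipschitz and compactly supported. By (3), the Lipschitz bound on $Z$, and $(\mathrm{RT}_0)$,

$$\partial_zq=-\frac{\varrho'+v\mu'}{1+|a|^2}+O(1)\,dz\ \ge\ -C\,dz$$

as measures, for every $x$. Hence the last integral is at most $C\|\nabla\eta\|_0^2$. This proves (15).

By (14) and (15), $\mathcal E'\le\mathcal O$. Also $\frac12\frac d{dt}\|\eta\|_0^2\le\|\eta\|_0(\|G\|_0+\|s\|_0)$. Gronwall's inequality completes the proof. ∎

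## 5. Nonlinear estimates

**Lemma 7 (a priori bound).** *Let $\varepsilon\in(0,1]$, and let $w$ solve (1), $(2_\varepsilon)$ on $[0,t_1]\subset[0,T]$, with profile in $\mathcal P_R$ and $w(0)\in\mathcal B_R$. Assume $(\mathrm{RT}_0)$ and $|Z|_{m-1}\le\Lambda$ on $[0,t_1]$. Then $w$ stays in $\mathcal B_{R_1}$, where $R_1$ depends only on $R,\Lambda,T$.*

*Proof.* By (3), $|b|_{m-1}\lesssim1$. Since $v_z=-\operatorname{div}_x(Jb)$, for almost every $z$ we have

$$J_t+\operatorname{div}_x(Jb)=\varepsilon\Delta_xJ .$$

The maximum principle gives $J\ge R^{-1}e^{-Ct}$. The usual transport energy estimate gives

$$\frac d{dt}\|J-1\|_{H^{m-2}_x}\lesssim\|b\|_{H^{m-1}_x}\big(1+\|J-1\|_{H^{m-2}_x}\big).$$

Thus $|w_z|_{m-2}\lesssim1$. Since $P_z=Jq+\varrho$ and $F_h=Jb$, we get $|(U,F)|_{m-2}\lesssim1$. So Lemma 6 applies.

For $|\alpha|\le m$, the triple $(\partial^\alpha w,\partial^\alpha P,\partial^\alpha F)$ solves the system of Lemma 6 with $s=0$ and

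$$r_\alpha=\partial^\alpha\mathcal F(U)-D\mathcal F(U)\partial^\alpha U .$$

Clearly $\|r_0\|_1\lesssim\|U\|_1$. For $\alpha\ne0$, $r_\alpha$ is a sum of terms

$$D^l\mathcal F(U)[\partial^{\beta_1}U,\dots,\partial^{\beta_l}U],\qquad l\ge2,\quad |\beta_i|\ge1,\quad \textstyle\sum_i\beta_i=\alpha .$$

Its $x$-derivatives have the same form, with total order $|\alpha|+1$. Apply the Gagliardo–Nirenberg product inequality to the bounded function $\nabla_xU$, for each $z$. This gives

$$\|r_\alpha\|_0\lesssim\|U\|_{|\alpha|-1},\qquad \|r_\alpha\|_1\lesssim\|U\|_{|\alpha|}.$$

From (1), $\|\nabla P\|_0\lesssim\|\nabla w\|_0$. Induction using (14) then gives $\|U\|_m\lesssim E_m(w)$. Summing Lemma 6 over $\alpha$, we obtain

$$E_m(w(t))\lesssim R+\int_0^tE_m(w)\,dt' .$$

Gronwall's inequality concludes the proof. ∎

**Lemma 8 (comparison).** *Let $\bar w$ solve (1), $(2_\varepsilon)$ on $[0,T]$, with profile in $\mathcal P_R$. Assume that it stays in $\mathcal B_R$ and satisfies $(\mathrm{RT}_0)$. Let $(w,\nabla P,F)(t)$ be approximate configurations with errors $g(t)$, such that $w,U,F\in C_tL^2_zH^{m-2}_x$ and*

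$$w_t=F_n+\varepsilon\Delta_xw+s .$$

*Let $0\le k\le m-3$, with $k=0$ if $\varepsilon>0$, and let $s$ be continuous in time for the norm $E_k$. Then*

$$\sup_t\big[E_k(w-\bar w)+\|(U-\bar U,F-\bar F)\|_k\big]\le C\Big[E_k\big((w-\bar w)(0)\big)+\sup_t\big(\|g\|_{k+1}+E_k(s)\big)\Big],$$

*where $C=C(R,T)$.*

*Proof.* Put $\eta=w-\bar w$, $\pi=P-\bar P$, $V=U-\bar U$ and $G=F-\bar F$. By Taylor's formula,

$$G=D\bar{\mathcal F}(\bar U)V+\lambda[V,V]+g,$$

where the entries of $\lambda$ and of $D\bar{\mathcal F}(\bar U)$ are coefficients. For $|\alpha|\le k$, the triple $\partial^\alpha(\eta,\pi,G)$ solves the system of Lemma 6 around $\bar w$, with forcing $\partial^\alpha s$ and

$$r=[\partial^\alpha,D\bar{\mathcal F}(\bar U)]V+\partial^\alpha(\lambda[V,V]+g).$$

By (10), (11) and Lemma 5,

$$\|r\|_1\lesssim\|V\|_k+\|g\|_{k+1}\lesssim E_k(\eta)+\|g\|_{k+1}.$$

Lemma 6 and Gronwall's inequality bound $E_k(\eta)$. Lemma 5 bounds the remaining terms. ∎

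## 6. Proof of Theorems 1 and 2

**The regularized problem.** Fix $\varepsilon\in(0,1]$. By Lemma 4 and $v_z=-\operatorname{div}_xF_h$, the map $w\mapsto v$ is Lipschitz from each $\mathcal B_{R'}$ to $X^{m-1}$. The operator $e^{\varepsilon t\Delta_x}$ preserves $\mathcal B_{R'}$. It maps $X^{m-1}$ to $X^m$ with norm $\lesssim1+(\varepsilon t)^{-1/2}$.

The contraction principle in Duhamel's formula therefore gives a solution $w^\varepsilon\in C_tX^m$ of $(2_\varepsilon)$ with datum $e^{\varepsilon\Delta_x}w_0\in\mathcal B_R$. It continues as long as it stays in some $\mathcal B_{R'}$.

This solution is smooth in $x$. Indeed, $w\mapsto v$ commutes with translations in $x$. Its Lipschitz bound and the singular Gronwall inequality thus bound the $x$-difference quotients of $w^\varepsilon$ in $X^m$. Hence $w^\varepsilon$ is bounded in $X^{m+1}$ on compact subintervals of its lifespan. Iterating with larger $m$ and using the equation, we get $w^\varepsilon\in C^1_tX^k$ for all $k$.

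**Uniform bounds.** For Theorem 1, let starred quantities be those of the time-independent configuration $w_0$, and let $T_*=1$. For Theorem 2, let them be those of $\bar w(t)$, and let $T_*=T$.

Choose $\theta_0\in(0,1]$ so that $|g|_{m-1}\le\theta_0$ implies $\|g\|_\infty\le1/(2R)$. Consider an interval of existence $[0,t_1]\subset[0,T_*]$ on which

$$|Z^\varepsilon-Z_*|_{m-1}\le\theta_0. \tag{17}$$

There $w^\varepsilon$ satisfies $(\mathrm{RT}_{1/(2R)})$. By Lemma 7, it stays in $\mathcal B_{R_1}$ with $R_1=R_1(R,T_*)$.

In the setting of Theorem 1, the equation gives $E_0(w^\varepsilon(t)-w_0)\lesssim t+\varepsilon$. Lemma 5 and (9) then yield

$$|Z^\varepsilon-Z_*|_{m-1}\le C(t+\varepsilon)^{1/(2m)}.$$

In the setting of Theorem 2, apply Lemma 8 around the unregularized solution $\bar w$, with $k=0$ and $s=\varepsilon\Delta_xw^\varepsilon$. With (12) and (9), this yields

$$|Z^\varepsilon-Z_*|_{m-1}\le C(D_0+\varepsilon)^{1/(2m)}.$$

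At $t=0$, both bounds hold without assuming (17), by Lemma 5. Their left sides are continuous in time, by (9).

Choose $T$ in Theorem 1, or $\theta$ in Theorem 2, so that the right side is at most $\theta_0/2$ for all small $\varepsilon$. By continuity, $w^\varepsilon$ exists on $[0,T]$, satisfies (17), and stays in $\mathcal B_{R_1}$.

**Passage to the limit.** Apply Lemma 8 around $w^\varepsilon$ to $w^{\varepsilon'}$, with $g=0$ and $s=(\varepsilon'-\varepsilon)\Delta_xw^{\varepsilon'}$. It gives

$$\sup_tE_0(w^\varepsilon-w^{\varepsilon'})\lesssim\varepsilon+\varepsilon' .$$

The limit $w\in C_tH^1$ stays in $\mathcal B_{R_1}$, by lower semicontinuity. By Lemma 5 and (9), $v^\varepsilon$ converges in $L^2$ and uniformly to the function $v$ associated with $w$. So $w$ is a solution and satisfies $(\mathrm{RT}_{1/(2R)})$.

Uniqueness is Lemma 8 around $w$, with $g=s=0$. The estimate in Theorem 2 is Lemma 8 around $\bar w$, with $s=0$, combined with (12). ∎

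## 7. Proof of Theorem 3

Theorem 2 alone gives only the rate $\delta^{1/2}$. Also, level sets inside the pure fluids may overturn before time $T$. We improve the rate with a corrector, and we avoid overturning by relabelling the pure fluids finitely many times. Constants below are independent of $\delta$ and $c_\delta$.

**Step 1: reference solutions.** Let $(\varrho_\delta,\mu_\delta)$ be the profile given by $c_\delta$, and $(\varrho_0,\mu_0)$ the one given by $c_0=\mathbf 1_{z>0}$. They differ by $O(\delta^{1/2})$ in $L^2$.

For $\delta\ge0$, we have $\varrho_\delta'=-(\rho_--\rho_+)c_\delta'$. The measure $\mu_\delta'$ has a density with respect to $c_\delta'$ that takes values in $M'([0,1])$. By (5), there is therefore $\kappa>0$ such that

$$\sup_{x,\,|z|\le\delta}|v-f_t(t)|\le\kappa\quad\Longrightarrow\quad\varrho_\delta'+v\mu_\delta'+\kappa|\mu_\delta'|\le0. \tag{18}$$

Choose $\chi\in C_c^\infty(\mathbb R)$ with $\chi=1$ on $[-1,1]$ and $\|\chi'\|_\infty\|f\|_\infty\le1/2$. The functions $\chi(z)f(t_0,x)$, $t_0\in[0,T]$, lie in a fixed $\mathcal B_{R_0}$. With the sharp profile, they represent the Muskat configuration at time $t_0$. The velocity is determined by $(\rho,\nu)$, so $v(\cdot,0)=f_t(t_0)$.

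By (18) and Theorem 1, there is $\tau>0$, independent of $t_0$, such that the sharp-profile solution $\bar w$ with $\bar w(t_0)=\chi f(t_0)$ exists on

$$I=[t_0,t_0+\tau]\cap[0,T]$$

with uniform bounds. Its trace at $z=0$ lies in $L^\infty_tH^{m+1/2}$ and solves the Muskat problem. By the uniqueness theorem of [NP], $\bar w(t,\cdot,0)=f(t)$ on $I$.

Thus $\bar v(t,\cdot,0)=f_t$. Since $\bar v$ is Lipschitz in $z$, (18) shows that $(\varrho_\delta,\mu_\delta,\bar v)$ satisfies $(\mathrm{RT}_\kappa)$ on $I$ for small $\delta$.

We prove the following claim.

> *Suppose the layered configuration at time $t_0$ is represented by $w_*\in\mathcal B_{R'}$, with $\|w_*(\cdot,0)-f(t_0)\|_{H^{m-9/2}}\le R'\delta$. Then, for small $\delta$, it continues on $I$. It is represented there by $w(t)\in\mathcal B_{R''}$ with $\|w(t,\cdot,0)-f(t)\|_{H^{m-9/2}}\le R''\delta$, where $R''$ is independent of $\delta$.*

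**Step 2: relabelling.** For $|z|\le\delta$, put $\zeta_0=w_*-f(t_0)$. For each such $z$, $\zeta_0(\cdot,z)$ is $O(1)$ in $H^{m+1/2}$. It is $O(\delta)$ in $H^{m-9/2}$, since $|\partial_zw_*|_{m-2}\le R'$. By interpolation, it is $O(\delta^{1/2})$ in $H^{m-2}$.

With $\langle D\rangle=(1-\Delta_x)^{1/2}$, extend $\zeta_0$ by

$$\zeta_0(\cdot,z)=e^{-(|z|-\delta)\langle D\rangle}\zeta_0(\cdot,\pm\delta),\qquad \pm z>\delta .$$

The part of $E_k(\zeta_0)$ coming from $|z|>\delta$ is bounded by $C\sum_\pm\|\zeta_0(\cdot,\pm\delta)\|_{H^{k+1/2}}$. In that region, $\partial_z\zeta_0$ is bounded in $L^\infty_zH^{m-2}_x$ and is $O(\delta^{1/2})$ in $L^\infty$.

Set $w(t_0)=\chi f(t_0)+\zeta_0$. For small $\delta$, this function lies in a fixed $\mathcal B_C$. It equals $w_*$ in the layer, so it represents the same density and viscosity. Moreover $E_{m-3}(\zeta_0)\lesssim\delta^{1/2}$.

Theorem 2 now gives a uniformly bounded solution $w$ on $I$. With $\zeta=w-\bar w$, that theorem and (8) give

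$$E_0(\zeta)+\|(U-\bar U,F-\bar F)\|_0+|Z-\bar Z|_{m-4}\lesssim\delta^{1/2}. \tag{19}$$

**Step 3: a corrector.** Let $[z]=\max(-\delta,\min(z,\delta))$, and define

$$Lh(x,z)=\chi(z)\int_0^{[z]}h(x,z')\,dz' .$$

With $W=L(F_h-\bar F_h)$, put

$$\hat w=w-L\zeta_z,\qquad \hat P=P-L(P_z-\bar P_z),\qquad \hat F=F-(\partial_zW,-\operatorname{div}_xW).$$

Then $\operatorname{div}\hat F=0$. Since $\partial_t\zeta_z=-\operatorname{div}_x(F_h-\bar F_h)$, we also have $\hat w_t=\hat F_n$.

We estimate $g=\hat F-\bar{\mathcal F}(\hat U)$ in two regions.

*Outside the layer.* The three integrands to which $L$ is applied are bounded in $L^\infty_zH^{m-2}_x$. Hence $(\hat U-U,\hat F-F)$ is $O(\delta)$ in $L^\infty_zH^{m-3}_x$, with support in a fixed bounded range of $z$. The two profiles agree here, so $F=\bar{\mathcal F}(U)$. Thus $g$ is $O(\delta)$ in $L^2_zH^{m-3}_x$ on this region.

*Inside the layer.* Write $\hat Z=(\nabla_x\hat w,\nabla_x\hat P,\hat F_n)$. By construction and (4),

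$$\hat w_z=\bar w_z,\qquad \hat P_z=\bar P_z,\qquad \hat F_h=\bar F_h,\qquad \hat Z-\bar Z=(Z-\bar Z)|_{z=0}.$$

Since $\bar F=\bar{\mathcal F}(\bar U)$, (19) shows that $g$ is $O(\delta^{1/2})$ in $L^\infty_zH^{m-4}_x$ here. The layer has width $2\delta$.

Together, the two regions give

$$\|g\|_{m-4}\lesssim\delta .$$

These formulas also show that $1+\hat w_z\gtrsim1$ for small $\delta$. Furthermore, $Z-\hat Z$ is $\chi$ times the difference of the traces of $Z-\bar Z$ at $[z]$ and at $0$. So it is bounded in $L^\infty_zH^{m-1}_x$. The remaining components of $(\hat U,\hat F)$ are bounded in $L^\infty_zH^{m-2}_x$ directly. Time continuity in $L^2_zH^{m-2}_x$ follows from that of $(U,F)$ and $(\bar U,\bar F)$ in $L^2_zH^{m-1}_x$. Hence Lemma 8 applies to $(\hat w,\nabla\hat P,\hat F)$.

At time $t_0$, we have $\hat w-\bar w=\zeta_0(\cdot,0)$ in the layer. Using Step 2 in both regions,

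$$E_{m-5}\big((\hat w-\bar w)(t_0)\big)\lesssim\delta^{1/2}\|\zeta_0(\cdot,0)\|_{H^{m-4}}+\sum_\pm\|\zeta_0(\cdot,\pm\delta)\|_{H^{m-9/2}}+\delta\lesssim\delta .$$

Lemma 8 with $k=m-5$ gives $E_{m-5}(\hat w-\bar w)\lesssim\delta$ on $I$. Since $\hat w=w$ at $z=0$, the trace inequality proves the claim.

Apply the claim at most $\lceil T/\tau\rceil$ times. Relabelling changes neither $(\rho,\nu)$ nor $w$ inside the layer. So the pieces form a solution of (IPM) on $[0,T]$. The bound $|w_z|_{m-2}\le C$ extends the $O(\delta)$ estimate from $z=0$ to all $|z|\le\delta$. The other bounds on $w$, and the bound on $\nabla\rho$, follow from $w\in\mathcal B_C$.

**Step 4: the velocity.** Work on one of the intervals $I$. Since $u^\delta\circ\Phi=(b,v+a\cdot b)$ with $b=F_h/J$, (19) gives

$$\|u^\delta\circ\Phi-u\circ\bar\Phi\|_0\lesssim\delta^{1/2}.$$

Define $\tilde z$ by $\Phi(x,z)=\bar\Phi(x,\tilde z)$. Then $|\tilde z-z|\lesssim|\zeta(x,z)|$. The sign of $\tilde z$ is that of $z+w(x,z)-f(x)$. Since $J\gtrsim1$ and $|w(x,0)-f(x)|\lesssim\delta$, it can differ from the sign of $z$ only when $|z|\le C\delta$.

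By (3), $u\circ\bar\Phi$ is Lipschitz in $z$ on each half-line. Its jump at $z=0$ is bounded by $C|\bar Z(x,0)|$. Therefore

$$|u\circ\Phi-u\circ\bar\Phi|\lesssim|\zeta|+|\bar Z(x,0)|\,\mathbf 1_{|z|\le C\delta}.$$

The right side is $O(\delta^{1/2})$ in $L^2$. Since $\Phi$ has bounded Jacobian, $\|u^\delta-u\|_{L^2}\lesssim\delta^{1/2}$. ∎
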